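\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Def}{Definition}
\newcommand{\Proof}{\noindent{\bf Proof: }}
\newcommand{\LL}{{\cal L}}
\renewcommand{\Im}{\mathop{\rm Im}}
\renewcommand{\Re}{\mathop{\rm Re}}

\begin{document}
\title{Local Rigidity of Liouville Metrics on the Two-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of the local Birkhoff conjecture for geodesic flows. Consider a Liouville metric on the two-torus whose two functions are Morse, with one minimum each. If a nearby real-analytic metric in its conformal class keeps the rational invariant tori, then it is again Liouville. Without the conformal assumption, the same conclusion holds for analytic integrable perturbations of the pair (metric, integral), and for nearby analytic metrics with the same marked length spectrum. We also obtain a non-perturbative characterization of tori of revolution.
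\end{abstract}

\section{Introduction}
\subsection{Results}

\begin{Def}
A metric on a rectangular torus with sides $e_1,e_2$ is called {\bf Liouville}, if it has the form
\begin{equation}\label{liou}
(f(x)+h(y))(dx^2+dy^2).
\end{equation}
For an arbitrary Riemannian metric on $T^2$, a primitive class $e\in H_1(T^2,\mathbb Z)$ is called {\bf foliated}, if every point lies on a shortest closed geodesic of this class.
\end{Def}

We denote by $\|\cdot\|$ the stable norm on $H_1(T^2,\mathbb R)$. Its value on an integer class is the least length of a closed curve in that class. These values form the {\it marked length spectrum}. For the metric (\ref{liou}), all primitive classes other than $\pm e_1,\pm e_2$ are foliated.

Throughout, $g_0$ is a smooth metric (\ref{liou}) such that each of $f,h$ has exactly two critical points, both nondegenerate. The oscillations of $f$ and $h$ need not be small.

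\begin{Th}\label{main}
Let $g$ be a real-analytic metric sufficiently $C^3$-close to $g_0$, for which all primitive classes other than $\pm e_1,\pm e_2$ are foliated. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $e_1$ and $e_2$ are orthogonal in a flat metric conformal to $g$;
\item[(b)] $\|me_1+ne_2\|=\|me_1-ne_2\|$ for all integers $m,n$;
\item[(c)] the geodesic flow has a nonconstant real-analytic integral on the unit tangent bundle.
\end{itemize}
Then $g$, written in its isothermal coordinates, is a Liouville metric.
\end{Th}

\begin{Cor}\label{conf}
Let $\lambda$ be real-analytic and sufficiently $C^3$-close to $f(x)+h(y)$. If all primitive classes other than $\pm e_1,\pm e_2$ are foliated for $\lambda(dx^2+dy^2)$, then $\lambda=\tilde f(x)+\tilde h(y)$.
\end{Cor}

Let $\theta$ be the Euclidean angle of a direction. The classical integral of $g_0$ is $F_0=f\sin^2\theta-h\cos^2\theta$.

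\begin{Cor}\label{integr}
Let a real-analytic metric sufficiently $C^3$-close to $g_0$ have a real-analytic integral sufficiently $C^1$-close to $F_0$. Then it is isometric to a Liouville metric.
\end{Cor}

\begin{Cor}\label{mls}
A real-analytic metric sufficiently $C^3$-close to $g_0$, with the same marked length spectrum, is isometric to a Liouville metric.
\end{Cor}

If only one class fails to be foliated, no closeness is needed.

\begin{Th}\label{rev}
Let $g$ be a real-analytic metric on $T^2$ for which all primitive classes other than $\pm e$ are foliated. Suppose the primitive class $e$ contains only one closed geodesic without conjugate points, and this geodesic is hyperbolic. Then $g$ has a nonzero Killing vector field.
\end{Th}

Conjugate points of a closed geodesic are always looked for along its infinite lift.

\subsection{History}

Since Dini, Liouville metrics have been the basic examples of surfaces admitting a nonproportional metric with the same unparameterized geodesics. Such a second metric gives an integral quadratic in velocities. This correspondence is a main tool in Matveev's proof of the projective Lichnerowicz--Obata conjecture \cite{Mat}. Quadratic integrals on the torus were classified by Kolokoltsov \cite{Kol}.

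The converse question is whether integrability forces this structure. It is known as a folklore conjecture; see \cite{Hen}, and \cite{BM} for the polynomial version. For polynomial integrals, Kozlov and Denisova \cite{KD} treated conformal factors that are trigonometric polynomials, and Bialy and Mironov \cite{BiM} treated the elliptic regions in degrees three and four. Corsi and Kaloshin \cite{CK} showed that integrability in a cone of directions is not sufficient. If {\it all} classes are foliated, the metric is flat \cite{Ban2}; Theorem~\ref{rev} concerns the next case.

For billiards, the corresponding local problem was solved by Avila, De Simoi and Kaloshin \cite{ADK} and by Kaloshin and Sorrentino \cite{KS}. Their hypothesis, the persistence of rational caustics, is the counterpart of ours. The closest earlier work on the torus is that of Henheik \cite{Hen}. It concerns linear deformations $f+h+\varepsilon\lambda_1$ preserving rational tori. When $f$ and $h$ are both nonconstant, it requires $\lambda_1$ to be a trigonometric polynomial, together with a smallness or genericity condition. Corollary~\ref{conf} applies to an individual analytic metric.

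We use complex solutions of the eikonal equation. Their variational description is due to Magnanini and Talenti \cite{MT}. Their graphs are holomorphic curves in the transport twistor space of Bohr and Paternain \cite{BP}. Holomorphic curves with boundary on a space of real geodesics go back to LeBrun and Mason \cite{LM}. Lemma~\ref{compact} follows the idea of the continuity theorem of Santambrogio and Vespri \cite{SV}. The Monge--Amp\`ere equation in Section~\ref{last} has an analogue for dimers \cite{KOS}.

\subsection{What is not proved}

Theorem~\ref{main} is local. It does not cover perturbations that open new resonances, nor functions $f,h$ with more critical points. The proof uses analyticity of $g$ essentially, but the neighborhood of $g_0$ does not depend on the radius of analyticity.

\section{Preliminaries: islands and the complex eikonal equation}

From now on $g$ satisfies the assumptions of Theorem~\ref{main} or of Theorem~\ref{rev}. Conditions (a)--(c) are not used before Section~\ref{last}. We write $T^2=\mathbb C/\Lambda$ and $g=\lambda|dz|^2$. In Theorem~\ref{main}, the lattice is then close to that of $g_0$, and $\lambda$ is $C^2$-close to $f+h$. The unit tangent and cotangent bundles are identified and denoted by $S$.

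\subsection{Minimal geodesics and islands}\label{islands}

A geodesic is {\it minimal}, if its lift to the plane minimizes length between any two of its points. We recall the following results of Morse--Hedlund theory, see \cite{Ban1}.

Shortest closed geodesics of a primitive class are simple and minimal. A minimal geodesic has an asymptotic direction, which depends continuously on it. Minimal geodesics with the same irrational direction do not cross. A minimal geodesic with the direction of a primitive class $e$ is either a lift of a shortest closed geodesic of this class, or is heteroclinic between two neighboring lifts. Such heteroclinics exist if $e$ is not foliated. The foliated classes give disjoint invariant graphs $T_e\subset S$, which are uniformly Lipschitz and cyclically ordered as the classes are.

Hence the two one-sided limits of these graphs coincide at every irrational or foliated direction. Let $e$ be an unfoliated class, and $\gamma$ its unique shortest closed geodesic. The two limits at $e$ are Lipschitz graphs $\Sigma^\pm$. They consist of $\gamma$ and of the heteroclinics moving to the left, respectively to the right, and they meet only along $\gamma$. The open region $U_e\subset S$ between them is the {\bf island} of $e$. Different islands have disjoint closures, and $U_{-e}=-U_e$. {\it Every vector outside the islands is tangent to a minimal geodesic.}

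For $g_0$, the only closed geodesic of class $e_1$ without conjugate points is the horizontal line at the minimum of $h$, and it is hyperbolic. Indeed, the line at the maximum has oscillating Jacobi fields, and all other geodesics of this class repeatedly touch caustics $y={\rm const}$. The same holds for $e_2$. By compactness and hyperbolicity we get the following property, for any constant $C$ fixed before the neighborhood of $g_0$ is chosen:
\begin{itemize}
\item[$(*)$] $\gamma$ is hyperbolic, and every other closed geodesic of its class with length at most $C$ has conjugate points.
\end{itemize}
In Theorem~\ref{rev}, this holds for every $C$.

\subsection{Elliptic and weak solutions}

Complex covectors with $g^{-1}(p,p)=1$ have the form
$$
p=\sqrt\lambda\,(\cos\theta\,dx+\sin\theta\,dy)=\tfrac12(\eta\,dz+\lambda\eta^{-1}d\bar z),\qquad \eta=\sqrt\lambda\,e^{-i\theta},\quad \theta\in\mathbb C/2\pi\mathbb Z.
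$$
Put $b=\Im\theta$. The points $(z,\theta)$ with $b=0$ are called {\it real}; they form $S$. With $\mu=\frac12\log\lambda$, the geodesic field is proportional to
$$
X=\cos\theta\,\partial_x+\sin\theta\,\partial_y+(\mu_y\cos\theta-\mu_x\sin\theta)\,\partial_\theta .
$$
By an {\it integral} we mean a locally defined analytic function, holomorphic in $\theta$ and annihilated by $X$. A section $\theta(z)$ gives a closed form $p$ if and only if
\begin{equation}\label{eik}
\cos\theta\;\theta_x+\sin\theta\;\theta_y=\mu_y\cos\theta-\mu_x\sin\theta .
\end{equation}
Therefore, if $W$ is an integral, a simple root of $W(z,\theta)={\rm const}$ solves (\ref{eik}). Also, the restriction of an integral to a solution with $b>0$ is holomorphic for the complex structure with $(1,0)$-form $dz-e^{2i\theta}d\bar z$.

\begin{Def}
An {\bf elliptic solution} is a smooth solution of (\ref{eik}) on all of $T^2$ with $b>0$. A {\bf weak solution} is a closed form $p=du+i\,dv$ on $T^2$, with $du$ bounded and $dv$ continuous, such that
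$$
*du=\frac{\sqrt{1+|dv|^2}}{|dv|}\,dv\ \ \mbox{where } dv\ne0,\qquad |du|\le1\ \ \mbox{a.e. where } dv=0 .
$$
\end{Def}

Here $u,v$ are real functions on the plane, norms refer to $g$, and $*$ is the rotation by $\pi/2$. An elliptic solution is a weak one, with $|dv|=\sinh b$. Where $dv\ne0$, it determines $\theta$.

We denote the cohomology class of $p$ by $I=P+iq$, and regard it as a linear function on $H_1(T^2,\mathbb R)=\mathbb C$. Put
$$
j(\beta)=\int_0^{|\beta|}\sqrt{1+t^2}\,dt,\qquad E(q)=\inf\Bigl\{\int_{T^2}j(\beta)\,d{\rm vol}_g:\ d\beta=0,\ [\beta]=q\Bigr\}.
$$
The function $E$ is finite, convex and even.

\begin{Lemma}\label{weak}
For weak solutions, the following statements hold:
\begin{enumerate}
\item The functional $P\wedge\,\cdot\,$ is a subgradient of $E$ at $q$. The form $dv$ is determined by $q$. It is also determined by the number $I(e)$, for any fixed $e\neq0$.
\item If $q\ne0$, $\omega\ne0$ and $q(\omega)=0$, then $|P(\omega)|>\|\omega\|$.
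\end{enumerate}
\end{Lemma}

\Proof The form $*du$ is a subgradient of the strictly convex function $j$ at $dv$. Hence, for a closed form $\beta$ of class $q'$,
$$\textstyle\int j(\beta)\ge\int j(dv)+P\wedge(q'-q),$$
with equality only for $\beta=dv$. Adding these inequalities for two solutions gives $(P-P')\wedge(q-q')>0$ unless $dv=dv'$. This proves the first statement.

By the duality between the stable norm and the sup-norm, there is a closed $\beta$ with $|\beta|\le1$ a.e. and $[\beta](\omega)=\|\omega\|$. Then $P\wedge q=\int|du||dv|>\int|dv|\ge|[\beta]\wedge q|$. Since $q(\omega)=0$, the wedge product with $q$ is proportional to evaluation on $\omega$. Lemma~\ref{weak} is proved.

\medskip
Let $B$ be the set of classes $q$ of elliptic solutions. We identify such a solution with its class $q$.

\begin{Lemma}\label{ell}
The following statements hold:
\begin{enumerate}
\item $B$ is open. It is a Riemann surface on which $\theta(z)$ and $I(e)$ are injective holomorphic functions, for every $z\in T^2$ and $e\ne0$.
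\item $B$ contains a neighborhood of infinity. There it has a coordinate $k$ such that
\begin{equation}\label{inf}
\eta(z)=k+O(k^{-1}),\qquad I(e)=\tfrac12\bigl(ke+\langle\lambda\rangle k^{-1}\bar e\bigr)+O(k^{-3}),
\end{equation}
where $\langle\lambda\rangle$ is the Euclidean mean. On bounded subsets of $B$, the function $b$ is uniformly bounded. These estimates are uniform for $g$ near $g_0$.
\end{enumerate}
\end{Lemma}

\Proof The difference of two elliptic solutions is $\frac12(\eta_1-\eta_2)(dz-e^{i(\theta_1+\theta_2)}d\bar z)$. It is closed, so it is a holomorphic 1-form for a complex structure on $T^2$. If it is nonzero, it has no zeros and its periods span $\mathbb C$. This gives injectivity.

The linearization of $dp=0$ is the operator $\bar\partial$ on $(1,0)$-forms. It maps onto the exact 2-forms, and its kernel is a complex line. The holomorphic implicit function theorem in H\"older spaces gives a one-parameter family of solutions. A holomorphic 1-form is determined by its imaginary periods, so $q$ is a local coordinate on the family.

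Now put $\eta=k(1+\psi)$, with $\psi$ of mean zero. The equation becomes $\psi=k^{-2}\partial_{\bar z}^{-1}\partial_z\bigl(\lambda/(1+\psi)\bigr)$. For large $k$ this is a contraction in a H\"older space, and (\ref{inf}) follows. These solutions pass through all points with large $b$. By injectivity, no other elliptic solution does. Lemma~\ref{ell} is proved.

\section{Limits of elliptic solutions}

\subsection{Compactness}

\begin{Lemma}\label{compact}
Let $p_n$ be elliptic solutions with bounded $q_n$. Then a subsequence converges to a weak solution: $dv_n\to dv$ uniformly and $du_n\to du$ weakly. On $\{dv\ne0\}$ the limit is smooth and $\theta_n\to\theta$ locally uniformly. The same holds for solutions belonging to metrics that converge to $g_0$.
\end{Lemma}

\Proof We must show that the bounded forms $dv_n$ are equicontinuous. Fix $\varepsilon>0$ and omit $n$. Equation (\ref{eik}) reads $\theta_{\bar z}=-e^{2i\theta}\theta_z+O(1)$. Thus $|\nabla\theta|^2\le C_\varepsilon({\rm Jac}\,\theta+1)$ where $b\ge\varepsilon/2$. For any function $\chi$, the form $\chi(b)\,d(\Re\theta)\wedge db$ is exact. Taking a cutoff for $\chi$, we see that $\int_{\{b\ge\varepsilon\}}|\nabla\theta|^2$ is uniformly bounded.

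By the Courant--Lebesgue lemma, for small $r$ every point is the center of a disk $\Delta$ of radius between $r^2$ and $r$ such that the part of $\theta(\partial\Delta)$ in $\{b\ge\varepsilon\}$ has length less than $\varepsilon$. Lift $\theta$ to a function $\Delta\to\mathbb C$. Cut off the coefficient and the inhomogeneous term of our Beltrami equation outside $\Delta\cap\{b>\varepsilon\}$. By \cite{AB}, the resulting linear equation has a solution $\theta^0$ with $|\theta^0|<\varepsilon$ on $\Delta$, if $r$ is small. Then $\theta-\theta^0$ is quasiregular, so it is open or constant on each component of $\Delta\cap\{b>\varepsilon\}$.

If $b\le5\varepsilon$ on $\partial\Delta$, the maximum principle gives $b\le7\varepsilon$ on $\Delta$. Otherwise consider the component adjacent to $\partial\Delta$. The map $\theta-\theta^0$ sends its boundary into the union of the half-plane $\{\Im\le2\varepsilon\}$ and a closed disk of radius $2\varepsilon$ disjoint from it. The image of the component is bounded and connected, so it lies in that disk. Hence the component is all of $\Delta$, and $\theta$ oscillates there by at most $6\varepsilon$.

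This proves equicontinuity. The defining relations pass to the limit, and smoothness follows from elliptic regularity. Lemma~\ref{compact} is proved.

\medskip
For such a convergent sequence, we denote by $\LL$ the set of accumulation points of the graphs of $\theta_n$. Its points over $z$ are real exactly when $dv(z)=0$.

\subsection{Real limit points propagate along geodesics}\label{chart}

Let $\sigma$ be a compact geodesic segment without conjugate points. In Fermi coordinates it is $\{x_0\le x\le x_1,\ y=0\}$. A point $(z,\theta)$ near its tangent lift determines a complex geodesic $y=Y(x)$. The values $y_0=Y(x_0)$ and $y_1=Y(x_1)$ are integrals, and they are coordinates on the space of these geodesics.

The function $\Im Y$ solves a real linear equation close to the Jacobi equation. So it has at most one zero, unless it vanishes identically. If $b>0$, then $\Im Y=0$ and $\Im Y'>0$ at $z$. Thus, for $x_0<x<x_1$,
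\begin{equation}\label{wedge}
b>0\quad\Longrightarrow\quad \Im y_0<0<\Im y_1 .
\end{equation}

\begin{Lemma}\label{prop}
Let $s\in\LL\cap S$ be tangent to $\sigma$ at an interior point. Then $\LL$ contains the tangent lift of one of the two parts into which this point divides $\sigma$. If the limit class $q$ is nonzero, then $\LL\cap S$ lies in the union of the islands.
\end{Lemma}

\Proof Consider the integral $\Psi=i(y_1-y_0)-y_0^2-y_1^2$ on a thin tube around the lift of $\sigma$. By (\ref{wedge}), $\Re\Psi\le-|y_0|^2-|y_1|^2$ for $b\ge0$.

Choose points $s_n\to s$ on the graphs. On the part of the $n$th graph inside the tube, $\Re\Psi$ is harmonic. Hence the component of $\{\Re\Psi>\Re\Psi(s_n)-1/n\}$ containing $s_n$ reaches the boundary of the tube. On this component $(y_0,y_1)\to0$ uniformly, so it can leave only through $x=x_0$ or $x=x_1$. The first statement follows.

If $s$ is outside the islands, its geodesic is minimal, so $\LL$ contains a whole ray $c(t)$ of it. Along the ray $dv=0$. Thus $v$ is constant and $u$ is 1-Lipschitz on it. A limit point $\omega$ of $c(t)/t$ then satisfies $\|\omega\|=1$, $q(\omega)=0$ and $|P(\omega)|\le1$. By Lemma~\ref{weak}, $q=0$. Lemma~\ref{prop} is proved.

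\medskip
In particular, every point of $\LL\cap S$ lies on an orbit segment of length $\rho$ contained in $\LL$. Here $\rho>0$ depends only on an upper bound for the curvature.

\section{The structure of an island}

Fix an unfoliated class $e$, with island $U$ and shortest geodesic $\gamma$ of length $\ell$.

\begin{Def}\label{good}
A number $w\ge\ell$ is {\bf good}, if there is an integral $W$ with $W(z,\bar\theta)=\overline{W(z,\theta)}$ and with compact level set $K_w=\{W=w\}\subset T^2\times\mathbb C/2\pi\mathbb Z$, such that:
\begin{enumerate}
\item for every $z$, the equation $W(z,\theta)=w$ has exactly two roots counted with multiplicity, and $W_{\theta\theta}<0$ at double roots;
\item for nonreal $w'$ near $w$, exactly one of the two nearby roots of $W=w'$ has $b>0$, and the resulting elliptic solution $p_{w'}$ has $I(e)=w'$;
\item $dW\neq0$ on $K_w$, if $w>\ell$.
\end{enumerate}
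\end{Def}

This is an open condition. By Lemma~\ref{ell}, $p_{w'}$ depends only on $w'$. The same lemma and continuity give the following property:
\begin{equation}\label{barrier}
\mbox{an elliptic solution through a point near $K_w$ has $I(e)$ equal to the value of $W$ there.}
\end{equation}

\begin{Th}\label{isl}
There are a number $w_*>\ell$ and a closed geodesic $\gamma_*$, called the {\bf core}, with the following properties. All $w\in[\ell,w_*)$ are good. The island $U$ is the union of the tangent lift of $\gamma_*$ and the tori $K_w\cap S$, $\ell<w<w_*$.
\end{Th}

The proof occupies the rest of this section.

\subsection{The separatrices}

\begin{Lemma}\label{start}
The number $\ell$ is good.
\end{Lemma}

\Proof By Moser's theorem \cite{Mos}, an analytic area-preserving map near a hyperbolic fixed point preserves the product of two analytic coordinates. This gives an integral $G$ near $\gamma$. It has a nondegenerate saddle transversally to $\gamma$, and its zero set is $\Sigma^+\cup\Sigma^-$.

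Carry $G$ by the flow along $\Sigma^+$ until it returns near $\gamma$, and call the result $\tilde G$. Complete $e$ to a positive basis $e,e'$. The graphs $T_{ne+e'}$ tend to $\Sigma^+$. Their orbits are closed, and make exactly one excursion along $\Sigma^+$ per period. Hence $\tilde G=G$ on them. So, in each fiber, the zeros of the analytic function $\tilde G-G$ accumulate at $\Sigma^+$, and $\tilde G=G$. The same argument applies to $\Sigma^-$. Thus $G$ extends to a neighborhood of $\Sigma^+\cup\Sigma^-$. Choose its sign so that $G>0$ in $U$.

Since $\Sigma^\pm$ are Lipschitz graphs, $G_{\theta\theta}<0$ along $\gamma$. Elsewhere on them $G_\theta\ne0$, with opposite signs on the two graphs. Thus $G=c$ has two roots for small $c$. For nonreal $c$ exactly one has $b>0$; near $\gamma$ this follows from the Morse lemma in $\theta$.

For small $c>0$, the two real roots merge along two closed curves near $\gamma$, the {\it caustics}. At a double root $XG=G_\theta=0$, so the direction $\theta$ is tangent to the caustic. Compute the periods of the two roots on a loop of class $e$ disjoint from $\gamma$. They are holomorphic near $c=0$, and for $c>0$ both equal the length of a caustic. So they are the same function $w(c)$, and $w(0)=\ell$. It is injective for nonreal $c$ by Lemma~\ref{ell}, and exceeds $\ell$ for $c>0$. Hence $w'(0)>0$, and we take $W=w(G)$. Lemma~\ref{start} is proved.

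\subsection{The maximal interval of good numbers}

Let $[\ell,w_*)$ be the maximal interval of good numbers. As $w$ increases, the two roots over $z$ move towards each other inside $U$. If they merge, at a value $w=r(z)$, they become nonreal. They stay nonreal afterwards, because $W_{\theta\theta}<0$ at double roots.

For $w>\ell$, the real double roots form the {\it folds} of $K_w\cap S$. There $dr\ne0$. Differentiating $XW=0$ in $\theta$ shows that $XW_\theta\ne0$ there as well. So the flow crosses the folds transversally, and along a crossing orbit $r$ has a nondegenerate minimum. We obtain the following picture.
\begin{itemize}
\item The set $N(w)$ over which the roots are nonreal is an open annulus around $\gamma$, increasing with $w$. It is bounded by two strictly convex caustics of class $e$ and length $w$. The folds are their tangent lifts.
\item $K_w\cap S$ is a Liouville torus, consisting of two sheets over the annulus $T^2\setminus N(w)$. Its geodesics touch the two caustics alternately. Consecutive tangencies are consecutive conjugate points, being the zeros of the Jacobi field tangent to the torus.
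\item The limits $p_{w\pm i0}$ are weak solutions with $q(e)=0$. They agree over $N(w)$.
\end{itemize}
Since $K_w$ has real points, (\ref{inf}) bounds $w_*$, uniformly for $g$ near $g_0$. We take this bound as the constant $C$ in $(*)$.

Put $N=\bigcup N(w)$ and $U_*=U\setminus\bigcup K_w$. The set $U_*$ is compact and invariant, and its geodesics avoid $N$. Take $w_n\nearrow w_*$, and elliptic solutions $p_{w_n+i\varepsilon_n}$ within distance $1/n$ of $K_{w_n}$. Pass to a limit as in Lemma~\ref{compact}.

\begin{Lemma}\label{noreal}
For this sequence, $\LL\cap S\subset U_*\cup(-U_*)$. In particular, $dv\ne0$ on $N$.
\end{Lemma}

\Proof The limit has $P(e)=w_*>\ell$. So $|du|\le 1$ fails somewhere, and $q\ne0$. By Lemma~\ref{prop}, $\LL\cap S$ lies in the islands. By (\ref{barrier}), it misses $\pm(U\setminus U_*)$. This suffices in the case of Theorem~\ref{rev}.

In the case of Theorem~\ref{main}, let $e=e_1$; we must exclude $U_{\pm e_2}$. Suppose this fails for a sequence of metrics tending to $g_0$. For each of them, $\LL\cap U_{\pm e_2}$ contains an orbit segment of length $\rho$. Its projection lies in $\{dv=0\}$. It also lies in $\bar N$, since outside $\bar N$ the set $\LL$ is contained in $\bar U$. Choose levels $w$ sufficiently close to $w_*$, and apply Lemma~\ref{compact} to a diagonal sequence. We get a weak solution for $g_0$ with $q(e_1)=0$, and a limit segment $\sigma$ on which $dv=0$.

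For $g_0$, the forms $\pm\bigl(\sqrt{f+c}\,dx+i\sqrt{\max(c-h,0)}\,dy\bigr)$ with $c\ge\min h$ are weak solutions. They realize all $q$ with $q(e_1)=0$. By Lemma~\ref{weak}, our $dv$ is the imaginary part of one of them, and the limit of the levels $w$ is at most $A=\oint\sqrt{f+c}\,dx$. Indeed, for $q\ne0$ the number $P\wedge q$ is determined by $dv$, and for $q=0$ we have $|du|\le1$.

The island $U_{e_2}$ lies between $T_{e_2+e_1}$ and $T_{e_2-e_1}$, which converge to the corresponding graphs of $g_0$. So $y$ is strictly monotone along $\sigma$. As $h\ge c$ on $\sigma$, there is a point $z\in\sigma$ with $h>c$.

This point is a limit of points of the annuli $N(w)$. Through each of these passes a closed level curve of $v$, of class $e_1$. Its length is less than $w$, since $du=|du|\,ds$ along it and $|du|>1$. In the limit we get a closed curve through $z$, of length at most $A$, on which $v$ is constant. It therefore stays in $\{h\ge c\}$. There $ds\ge\sqrt{f+c}\,|dx|$, with strict inequality near $z$. So its length exceeds $A$, a contradiction. Lemma~\ref{noreal} is proved.

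\subsection{The limit caustics}

We work in the plane, with one lift of $T^2\setminus N(w)$. Its boundary curves converge to convex curves $\Gamma,\Gamma'$, which bound two neighboring lifts of $N$. The folds converge to the connected sets of positively oriented supporting vectors of $\Gamma$ and $\Gamma'$. These sets lie in $U_*$. Neither curve touches itself, since $U_*$ contains no pair of opposite vectors.

\begin{Lemma}\label{fold}
One of the following holds:
\begin{enumerate}
\item $\Gamma=\Gamma'$ covers a closed geodesic, and $U_*$ is its tangent lift.
\item Near every supporting vector $s$ of $\Gamma$ or $\Gamma'$, the corresponding folds and the adjacent nonreal parts of $K_{w_n}$ are given by equations $H_n=0$. Here $H_n$ are integrals, real on $S$, converging along a subsequence to an integral $H$ with $H=H_\theta=0$, $dH\ne0$ and $H_{\theta\theta}\ne0$ at $s$.
\end{enumerate}
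\end{Lemma}

\Proof Let $s$ support $\Gamma$ at $z_0$. Let $c$ be its geodesic, and $J$ the maximal segment of $c$ through $z_0$ contained in $\Gamma$. It may be a point.

{\bf Case 1: $J$ contains conjugate points.} By $(*)$, this includes the case when $\Gamma$ is a geodesic. Take consecutive conjugate points $z_1,z_2\in J$. Approximate $c$ by geodesics tangent to the caustics near $z_1$. Their next tangency is with the other caustic, and it tends to $z_2$. Hence $z_2\in\Gamma\cap\Gamma'$, and similarly $z_1\in\Gamma\cap\Gamma'$.

The two lifts of $N$ reach these points from opposite sides of $c$. So every geodesic of $U_*$ close to $c$ passes through both $z_1$ and $z_2$. Suppose such geodesics accumulate at $c$. By analyticity and the first variation formula, all geodesics from $z_1$ then reach $z_2$ at the same time. This is impossible, as there are minimal geodesics through $z_1$.

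Thus the tangent lift of $J$ is open and closed in the connected set of supporting vectors, and $J=\Gamma$. Every point of $\Gamma$ can now serve as $z_1$, so $\Gamma=\Gamma'$. This is the first alternative.

{\bf Case 2: $J$ is compact and has no conjugate points.} Use the coordinates of Section~\ref{chart} on a slightly longer segment $\sigma$. Near $\sigma$, the lift of $N$ lies on one side, say $y>0$, and its closure meets $\sigma$ only in $J$. Let $A_n$ be the part of $K_{w_n}\cap\{b\ge0\}$ in a thin tube that lies over the closure of this lift of $N(w_n)$.

We claim that a limit point of the sets $A_n$ with $y_1=0$ lies on the tangent lift of $J$. By (\ref{wedge}) it is real, so by Lemma~\ref{noreal} its geodesic $Y$ avoids $N$. If $Y\not\equiv0$, it has a strict sign for $x<x_1$. If $Y<0$, it misses $\bar N$, although it contains our limit point. If $Y>0$, it crosses a short segment going from $z_0$ into $N$. Both are impossible, which proves the claim.

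Consequently, for small $\delta$ and large $n$, the function $y_1$ maps $A_n\cap\{|y_1|<\delta\}$ properly to the half-disk $\{|y_1|<\delta,\ \Im y_1\ge0\}$. It is holomorphic inside, and exactly the fold goes to the real axis. By convexity, the fold passes through this region once. The derivative of $y_1$ along the fold is nonzero, being the value at $x_1$ of a nonzero Jacobi field that vanishes at the tangency. So the map has degree one.

Thus $A_n$ is a graph $y_0=\phi_n(y_1)$ over the half-disk, with $\phi_n$ bounded and real on the real axis. By reflection and Montel's theorem, a subsequence converges on the whole disk to a function $\phi$. Put $H_n=y_0-\phi_n(y_1)$ and $H=y_0-\phi(y_1)$. Then $dH\ne0$, and $H=H_\theta=0$ at $s$.

A nonreal geodesic of the chart has at most one real point. Hence all roots of $H_n$ near $s$ with $b>0$ belong to $A_n$. In particular, there is at most one over each $z$.

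Let $m\ge2$ be the order of vanishing of $H(z_0,\cdot)$ at $s$. If $m=\infty$, all geodesics of the graph of $\phi$ pass through $z_0$. Then $\LL$ has nonreal points over $z_0$, although $dv(z_0)=0$. So $m$ is finite. Choose isothermal coordinates with $s=(0,0,0)$. From $XH=0$ we get $H_x=0$, and hence $H_y\ne0$ at $s$.

If $m\ge4$, then for small $y$ of a suitable sign $H(0,y,\cdot)$ has at least two distinct roots with $b>0$. The same then holds for $H_n$, which is impossible.

If $m=3$, differentiating $XH=0$ gives $H_{x\theta}=-H_y\ne0$. So $\{H=H_\theta=0\}$ is a regular real curve, along which $H_{\theta\theta}$ has a simple zero. This persists for $H_n$. But each real geodesic of the graph of $\phi_n$ has only one point with $\partial_\theta H_n=0$, since such points are zeros of a Jacobi field. That point is on the fold. There $H_n$ is a nonvanishing multiple of $W-w_n$, and $W_{\theta\theta}\ne0$, a contradiction.

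Thus $m=2$. Lemma~\ref{fold} is proved.

\subsection{Proof of Theorem~\ref{isl}}

The first alternative of Lemma~\ref{fold} is the assertion of the theorem. We assume the second, and show that $w_*$ is good, contrary to its definition.

The curves $\Gamma,\Gamma'$ are now analytic and strictly convex. They are disjoint: near a common point, geodesics tangent to one of them would enter the domain bounded by the other.

{\bf The nonreal part.} Let $K$ be the union of the limit solution over $N$, its complex conjugate, and the two limit folds. It is a smooth torus; near a fold, $b$ and the coordinate along the caustic are coordinates on it.

Allow $x,y$ to have small imaginary parts. Then $X$ defines a holomorphic foliation by curves of a complex threefold. The tangent planes of $K$ meet $\mathbb CX$ trivially. For $b\neq0$, this is because $(\cos\theta,\sin\theta)$ is not a multiple of a real vector. On a fold, the tangent plane is spanned by $i\partial_\theta$ and $X+\kappa\partial_\theta$, where $\kappa\ne0$ is proportional to the curvature of the caustic.

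Include $K$ in a real four-dimensional submanifold $Z$ transversal to the foliation. The local leaf spaces make $Z$ a complex surface, and $dp$ gives it a holomorphic symplectic form. Integrals are holomorphic on solutions, and near the folds $K$ lies in $\{H=0\}$. So $K$ is a compact complex curve of genus one in $Z$. Its normal bundle $\nu$ is isomorphic to $T^*K$, hence trivial.

The analogous tori for $w_n$, moved into $Z$ along the leaves, are compact curves converging to $K$. They are distinct, since $p$ has period $w_n$ on them. By \cite{Nam}, the compact curves near $K$ are parameterized by an analytic subset of a neighborhood of $0$ in $H^0(K,\nu)=\mathbb C$. This subset is not discrete, so it is a full neighborhood. Nonzero sections of $\nu$ have no zeros, so the curves fiber a neighborhood of $K$.

The period of $p$ on the cycle $e$ is holomorphic on the base of this fibration. Its derivative is a period of a nonzero holomorphic 1-form on $K$, so it is nonzero. This period defines an integral $W$ near $K$, with $dW\ne0$. It equals $w_n$ on the surfaces $\{H_n=0\}$. By Lemma~\ref{weak}, $K$ does not depend on the sequence $w_n$. So $W$ extends the integrals of all levels $w<w_*$ close to $w_*$. In particular, it is real on $S$.

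{\bf The real part.} We claim that the lengths of the geodesic arcs between consecutive tangencies stay bounded as $w\to w_*$. Otherwise such arcs converge to a ray in $U_*$ without interior conjugate points. Each sheet is a graph, so the ray has no transversal self-intersections in the annulus $T^2\setminus N$. Also, $U_*$ contains no opposite vectors. By the Poincar\'e--Bendixson argument, the ray accumulates on a simple closed geodesic without conjugate points. The closed unit forms given by the sheets restrict to arclength on the arcs and have period $w$. So this geodesic has class $e$ and length $w_*$, contrary to $(*)$.

Hence every geodesic tangent to one limit caustic touches the other at its next conjugate point. These arcs form two compact invariant annuli, the limits of the two sheets. Between the folds they project by local diffeomorphisms. So they lie over the interior of $T^2\setminus N$, and are graphs there. They are disjoint there, since their arcs start on different caustics.

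Carry $W$ by the flow along each annulus, from one fold to the other. The result agrees with $W$ on the tori with $w<w_*$, which fill an open set. By analyticity, it agrees identically. Thus $W$ is defined near the union of $K$ and the two annuli, and this union is its level $w_*$. It has two roots over each point. The signs of $W_{\theta\theta}$ on the folds and of $W_\theta$ on the sheets are inherited from $w<w_*$. So all conditions of Definition~\ref{good} hold, which is the desired contradiction. Theorem~\ref{isl} is proved.

\section{Proofs of Theorems~\ref{main} and \ref{rev}}

\subsection{Elliptic solutions fill the fibers}

For an unfoliated class $e$, consider the solutions $p_{w+i0}$, $\ell\le w<w_*$, and their limit at $w_*$. Their classes $q$ fill a segment that starts at $0$ and lies on the line $q(e)=0$. We call it a {\bf slit}.

\begin{Lemma}\label{fill}
The following statements hold:
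\begin{enumerate}
\item $B$ is the complement of the slits.
\item Fix $z\in T^2$. With finitely many exceptions, every point $(z,\theta)$ with $b>0$ lies on an elliptic solution or on one of the sets $K_w$. As $b\to0$, the corresponding class $q$ approaches the slits.
\end{enumerate}
\end{Lemma}

\Proof The slits miss $B$ by Lemma~\ref{weak}. Their complement is connected and meets $B$. So it suffices to exclude a point $q_0\in\partial B$ outside the slits.

Fix $e\neq0$, and identify $B$ with its image $\Omega\subset\mathbb C$ under $I(e)$. Let $w_0\in\partial\Omega$ be a limit value of $I(e)$ as $q\to q_0$. By Lemmas~\ref{weak} and \ref{compact}, solutions with $I(e)$ near $w_0$ have $q$ near $q_0$.

Consider a convergent sequence of solutions tending to a point of $\partial\Omega$ near $w_0$. Its limit is not elliptic, so $\LL\cap S\ne\emptyset$. By Lemma~\ref{prop}, this set lies in the islands. It misses the sets $K_w$: otherwise $q$ would be on a slit, by (\ref{barrier}) and Lemma~\ref{weak}. By Theorem~\ref{isl}, it lies on the cores, and it contains an arc of length $\rho$.

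Choose finitely many points on the cores, so that every such arc contains one. Let $(z_a,\theta_a)$ be all the unit tangent vectors of the cores at these points. Then
$$\Phi=\prod_a\bigl(e^{i\theta(z_a)}-e^{i\theta_a}\bigr)$$
is holomorphic and nonzero on $\Omega$, and tends to zero at $\partial\Omega$ near $w_0$. Rad\'o's theorem says that a continuous function, holomorphic outside its zero set, is holomorphic. Applied to $\Phi$ extended by zero, it shows that $w_0$ is an isolated point of $\mathbb C\setminus\Omega$. The functions $e^{i\theta(z_a)}$ then extend to $w_0$, with modulus less than one by the maximum principle. So $\Phi(w_0)\neq0$, a contradiction.

The points covered in the second statement form an open subset of the fiber. Consider a limit point of this subset with $b>0$. By Lemmas~\ref{weak} and \ref{compact}, it is again covered, unless the limit class $q$ is the outer end of a slit. Each end accounts for at most one point of the fiber. The claim follows by connectedness. Finally, if $b\to0$, the limit has $dv(z)=0$, so its class is not in $B$. Lemma~\ref{fill} is proved.

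\subsection{Proof of Theorem~\ref{rev}}

Let $G(z,\theta)$ be the period $I(e)$ of the solution through $(z,\theta)$. By Lemmas~\ref{ell} and \ref{fill} and by (\ref{barrier}), it is holomorphic in $\theta$ for $b>0$; the exceptional points are removable. As $b\to0$, we have $\Im G=q(e)\to0$. By reflection and (\ref{inf}), $G$ is a real trigonometric polynomial in $\theta$ with leading term $\frac12e\eta$. It is odd under $p\mapsto-p$. Hence $G=p(e)$.

This function is constant on solutions whose graphs fill an open set, so $XG=0$ by (\ref{eik}). Thus the constant vector field $e$ is a Killing field. Theorem~\ref{rev} is proved.

\subsection{Proof of Theorem~\ref{main}}\label{last}

Write $I_j=I(e_j)=P_j+iq_j$, and let $\ell_j=\|e_j\|$. The slits lie on the coordinate axes, so $B$ contains the four open quadrants. On $B$ the function $E$ is real-analytic, with $\nabla E=(-P_2,P_1)$ by Lemma~\ref{weak}. Since $B$ is a complex curve, $dI_1\wedge dI_2=0$. The real part of this identity is
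\begin{equation}\label{MA}
\det D^2E=1 .
\end{equation}
Let $Q=\{q_1,q_2>0\}$ and $\tau(q_1,q_2)=(-q_1,q_2)$. Since $E$ is even, $E=E\circ\tau$ on both axes.

\begin{Lemma}\label{sym}
Each of the conditions (a), (b), (c) implies $E=E\circ\tau$.
\end{Lemma}

\Proof By evenness, it suffices to prove this on $Q$.

(a) Take $e_1$ real and $e_2$ imaginary. Substituting $\bar k$ for $k$ in (\ref{inf}) gives $\nabla(E-E\circ\tau)=O(|q|^{-3})$. Integrating from an axis along a circle, we get $E-E\circ\tau\to0$ at infinity. The difference of two convex solutions of (\ref{MA}) solves a linear elliptic equation. By the maximum principle, it vanishes on $Q$.

For the other two cases we use $w=I_1$ as a coordinate on $B$. It suffices to prove
\begin{equation}\label{mirror}
I_2(\bar w)=-\overline{I_2(w)}
\end{equation}
on some open subset of $I_1(Q)$. Indeed, then $\nabla(E-E\circ\tau)=0$ there, and by analyticity on all of $Q$.

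(b) For real $w$ slightly less than $\ell_1$, the level $W=w$ of Lemma~\ref{start} consists of two disjoint invariant graphs. They are closed unit forms calibrating their geodesics. So their classes lie on the boundary of the unit ball dual to the stable norm. They are distinct, since an exact form has zeros. Thus they are the two boundary points with $P_1=w$. By (b), their coordinates $P_2$ are opposite. These coordinates are the boundary values of $I_2$ from the two half-planes. This gives (\ref{mirror}) near $w=\ell_1$.

(c) Let $F$ be the integral. Replacing it by its even part, or by the square of its odd part, we may assume $F(-p)=F(p)$. For small $q$, an elliptic solution is uniformly close to $S$. So $F$ is holomorphic on it, hence constant. For the solutions $p_{w'}$ near the separatrices of $e_j$, this constant is a single nonconstant holomorphic function $\psi_j(w')$ near $\ell_j$. Indeed, evaluation at a point off $\gamma$ extends it from each half-plane, and the extensions agree for $w'>\ell_j$.

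The solutions near the separatrices of $-e_2$ with $q_2>0$ belong to $Q$. As they tend to the separatrix, $I_1$ tends to a real number $a$ with $|a|<\ell_1$. Nonreal boundary points of $I_1(Q)$ come from the axis $q_2=0$, so they accumulate on the real axis only at $a$. Comparing with the behavior at infinity, we see that $I_1(Q)$ contains a one-sided neighborhood of $(a,\infty)$ and stays away from each point of $(-\infty,a)$.

As $w$ tends to $(a,\ell_1)$, we have $q\to0$ by Lemma~\ref{weak}. By reflection, $F$ and $I_2$ therefore have real-analytic boundary values $\phi(w)$ and $\pi(w)$ on $(a,\ell_1)$. In the same way, $\tau Q$ gives functions $\tilde\phi,\tilde\pi$ on an interval $(\tilde a,\ell_1)$. Near $\ell_1$, both $\phi$ and $\tilde\phi$ equal $\psi_1$. So they agree wherever both are defined.

Near $a$, put $t=\ell_2+\pi(w)>0$. The derivative $dw/dt$ is, up to sign, the integral of $\partial_\theta p/W_\theta$ along a loop of class $e_1$, where $W$ belongs to $-e_2$. Near the shortest geodesic of this class, $|W_\theta|$ is comparable to $\sqrt{t+{\rm dist}^2}$. Hence $w-a$ is comparable to $t\log(1/t)$. On the other hand, $\phi(w)=\psi_2(\ell_2-t)$ differs from its limit by a quantity comparable to a positive integer power of $t$. So $\phi$ does not extend analytically to $a$. Likewise, $\tilde\phi$ does not extend to $\tilde a$. Therefore $a=\tilde a$.

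Near $a$ we now have $\psi_2(-\pi)=\psi_2(\tilde\pi)$. The function $\psi_2$ is monotone just to the left of $\ell_2$, so $\tilde\pi=-\pi$. This gives (\ref{mirror}). Lemma~\ref{sym} is proved.

\medskip
By (\ref{inf}), $E$ is asymptotic to a multiple of the Euclidean $|q|^2$. So Lemma~\ref{sym} implies $e_1\perp e_2$ in all three cases, and we take $e_1$ real. It also gives $I_1\circ\tau=\bar I_1$ and $I_2\circ(-\tau)=\bar I_2$. Thus $\pm\tau$ are antiholomorphic, and the axes are analytic curves meeting at right angles at $k=\infty$.

The Riemann surface $Q$ is simply connected and carries the nonconstant bounded functions $e^{i\theta(z)}$. Let $G$ map it conformally onto the upper half-plane, sending the corner $k=\infty$ to $\infty$. Extend $G$ to the other quadrants by $G\circ\tau=\bar G$ and $G(-q)=G(q)$. By reflection, $G=\kappa k^2+O(1)$ at infinity, with real $\kappa\ne0$. For bounded $q$ the function $G$ is bounded, and $\Im G\to0$ as $q$ approaches the axes.

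Fix $z$, and use Lemma~\ref{fill} to regard $G$ as a function of $\theta$. Consider a nonexceptional point whose class $q$ lies on the axis $q_j=0$. There $I_j$ is a local holomorphic coordinate on the fiber; on $K_w$ this follows from (\ref{barrier}), since nonreal roots are simple. In this coordinate $G$ commutes with conjugation, and $\Im G\to0$ on the real axis. So $G$ is holomorphic there. The exceptional points are removable, and $\Im G\to0$ as $b\to0$.

By reflection, $G$ is a real trigonometric polynomial in $\theta$. It is even in $p$ and has leading term $\kappa\eta^2$. Hence
$$
G=2\kappa(p_x^2-p_y^2)+c(x,y).
$$
It is constant on every elliptic solution, so $c$ is smooth and $XG=0$. The last equation means $c_x=-2\kappa\lambda_x$ and $c_y=2\kappa\lambda_y$. Thus $\lambda_{xy}=0$. Theorem~\ref{main} is proved.

\subsection{Proofs of the corollaries}

Corollary~\ref{conf} is case (a) of Theorem~\ref{main}.

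For Corollary~\ref{integr}, let $F$ be the integral and $e$ an unfoliated class. By Section~\ref{islands}, some other geodesic is asymptotic to a shortest closed geodesic $\gamma$ of class $e$. It lies on the same level of $F$. If $dF\ne0$ along $\gamma$, the commuting Hamiltonian flow of $F$ fills a neighborhood of $\gamma$ in this level with closed orbits, which is impossible. So $\gamma$ lies in the critical set of $F$. This set is close to the critical set of $F_0$, which consists of circles of classes $\pm e_1,\pm e_2$. Hence $e$ is one of these classes, and case (c) applies.

For Corollary~\ref{mls}, recall that a primitive class is foliated if and only if the stable norm is differentiable at it \cite{Ban2}. So $g$ and $g_0$ have the same foliated classes. The stable norm of $g_0$ is symmetric, since its invariant graphs $\pm\sqrt{f+c}\,dx\pm\sqrt{h-c}\,dy$ occur with all signs. Hence case (b) applies. The corollaries are proved.

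\begin{thebibliography}{99}
\bibitem{AB} L. Ahlfors, L. Bers, Riemann's mapping theorem for variable metrics, Ann. of Math. 72 (1960).
\bibitem{ADK} A. Avila, J. De Simoi, V. Kaloshin, An integrable deformation of an ellipse of small eccentricity is an ellipse, Ann. of Math. 184 (2016).
\bibitem{Ban1} V. Bangert, Mather sets for twist maps and geodesics on tori, Dynamics Reported 1 (1988).
\bibitem{Ban2} V. Bangert, Geodesic rays, Busemann functions and monotone twist maps, Calc. Var. 2 (1994).
\bibitem{BiM} M. Bialy, A. Mironov, Cubic and quartic integrals for geodesic flow on 2-torus via a system of the hydrodynamic type, Nonlinearity 24 (2011).
\bibitem{BP} J. Bohr, G. Paternain, The transport Oka--Grauert principle for simple surfaces, J. \'Ec. polytech. Math. 10 (2023).
\bibitem{BM} K. Burns, V. Matveev, Open problems and questions about geodesics, arXiv:1308.5417.
\bibitem{CK} L. Corsi, V. Kaloshin, A locally integrable non-Liouville analytic geodesic flow, preprint, 2018.
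\bibitem{Hen} J. Henheik, Deformational rigidity of integrable metrics on the torus, arXiv:2210.02961.
\bibitem{KS} V. Kaloshin, A. Sorrentino, On the local Birkhoff conjecture for convex billiards, Ann. of Math. 188 (2018).
\bibitem{KOS} R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae, Ann. of Math. 163 (2006).
\bibitem{Kol} V. Kolokoltsov, Geodesic flows on two-dimensional manifolds with an additional first integral that is polynomial in the velocities, Math. USSR-Izv. 21 (1983).
\bibitem{KD} V. Kozlov, N. Denisova, Polynomial integrals of geodesic flows on a two-dimensional torus, Mat. Sb. 185 (1994).
\bibitem{LM} C. LeBrun, L. Mason, Zoll manifolds and complex surfaces, J. Differential Geom. 61 (2002).
\bibitem{MT} R. Magnanini, G. Talenti, On complex-valued solutions to a 2D eikonal equation. I, Contemp. Math. 238 (1999).
\bibitem{Mat} V. Matveev, Projective Lichnerowicz--Obata conjecture, arXiv:math/0407337.
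\bibitem{Mos} J. Moser, The analytic invariants of an area-preserving mapping near a hyperbolic fixed point, Comm. Pure Appl. Math. 9 (1956).
\bibitem{Nam} M. Namba, On maximal families of compact complex submanifolds of complex manifolds, T\^ohoku Math. J. 24 (1972).
\bibitem{SV} F. Santambrogio, V. Vespri, Continuity in two dimensions for a very degenerate elliptic equation, Nonlinear Anal. 73 (2010).
\end{thebibliography}

\end{document}
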